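\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb R^{3\times3}}
\newcommand{\Mp}{\mathbb R^{3\times3}_+}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{\sc A quasiconvex elastic energy with non-standard growth and no minimisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth, frame-indifferent, quasiconvex stored energy in three dimensions for which the pure displacement problem, with an affine boundary datum and no loads, has no minimiser. The density blows up as the determinant tends to zero and satisfies the coercivity hypothesis of Ball's existence theorem. The total energy can be made coercive in any prescribed $W^{1,p}$, $p<+\infty$. This answers the first of Ball's open problems in elasticity in the negative.

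We also show that no pointwise coercivity condition restores existence when body forces are allowed, and we give an application to a damage model with perimeter penalisation.
\end{abstract}

\section{Introduction}

In \cite{BZ}, Barroso and Zappale studied the relaxation of the two-phase energy
\begin{equation}\label{Fd}
F_d(\chi,u):=\int_\Omega \chi W_1(\nabla u)+(1-\chi)W_0(\nabla u)\,dx+\kappa\int_\Omega\chi\,dx+|D\chi|(\Omega),
\end{equation}
where $\chi\in BV(\Omega;\{0,1\})$ and $u\in W^{1,p}$, while $W_0$ may grow with an exponent $q>p$. The model comes from optimal design and from brutal damage. Although it is vectorial, their main theorem assumes convex densities. They extend it to closed $W^{1,p}$-quasiconvex $W_0$ (see \cite{K} for this notion) and to densities with convex quasiconvex envelopes. Morrey's quasiconvexity, which is the right condition under standard growth \cite{Mo,AF}, is not covered.

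The same difficulty is present for a single phase, and it is an old one in nonlinear elasticity. Let $\Mp$ be the set of matrices with positive determinant. By a \emph{stored energy} we mean a continuous function $W:\M\to[0,+\infty]$ which is finite exactly on $\Mp$ and is \emph{frame-indifferent}, that is, $W(R\xi)=W(\xi)$ for all $R\in SO(3)$. Given a non-empty, bounded, open set $\Omega\subset\R^3$ and $A\in\Mp$, the pure displacement problem consists in minimising
\begin{equation}\label{I}
I(u):=\int_\Omega W(\nabla u(x))\,dx\qquad\text{in}\qquad \mathcal A_r:=Ax+W^{1,r}_0(\Omega;\R^3).
\end{equation}
Ball \cite{B77} proved existence of minimisers for coercive polyconvex $W$. By \cite{MQY} it suffices that
\begin{equation}\label{ball}
W(\xi)\ge c\big(|\xi|^2+|\cof\xi|^{3/2}\big)-C.
\end{equation}
Problem 1 in \cite{B02} asks for a proof of existence for quasiconvex stored energies such that
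\begin{equation}\label{blow}
W(\xi)\to+\infty\quad\text{as }\det\xi\to0^+.
\end{equation}

We refer to \cite{BK} for a survey of this question. A relaxation formula compatible with \eqref{blow} was obtained in \cite{CD} when the quasiconvex envelope is polyconvex. Existence for some planar, non-polyconvex energies was proved in \cite{AFGKK}. For finite integrands with a small gap between $p$ and $q$ there is a theory of relaxed functionals and their minimisers \cite{FM,GK}. In the negative direction, Ball and Murat \cite{BM} showed that cavitation can destroy lower semicontinuity in $W^{1,p}$ for $p<3$, and hence existence under suitable body forces; see also \cite{KRW}. That mechanism affects polyconvex energies too, and it disappears for $p\ge3$.

In this paper we show that quasiconvexity does not imply existence.

\begin{theorem}\label{main}
Let $3<p<+\infty$ and $\varrho>0$. Let $W_*$ be a quasiconvex stored energy such that $W_*(\xi)\le C(1+|\xi|^3)$ whenever $\det\xi\ge1$. Then there are a quasiconvex stored energy $W$, an exponent $q<+\infty$ and a matrix $A\in\Mp$ such that the following hold for every $\Omega$.
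\begin{enumerate}
\item[a)] $W(\xi)=W_*(\xi)$ for $|\xi|\le\varrho$, $W\in C^\infty(\Mp)$ if $W_*\in C^\infty(\Mp)$, and, for some $c,C>0$,
\begin{equation}\label{growth}
\max\{W_*(\xi),\,c|\xi|^3-C\}\le W(\xi)\le W_*(\xi)+C(1+|\xi|^q).
\end{equation}
\item[b)] $I$ is coercive on $\mathcal A_p$, that is, $\int_\Omega|\nabla u|^p\,dx\le C(1+I(u))$ for all $u\in\mathcal A_p$.
\item[c)] The infimum of $I$ on $\mathcal A_r$ is finite, is the same for all $1\le r\le p$, and is not attained. There is a minimising sequence of quasiconformal homeomorphisms converging to $Ax$ weakly in $W^{1,p}$.
\end{enumerate}
\end{theorem}

The lower bound in \eqref{growth} implies \eqref{ball} and, together with the continuity of $W$, also \eqref{blow}. So polyconvexity cannot be replaced by quasiconvexity in Ball's theorem. An admissible choice of $W_*$ is
\begin{equation}\label{model}
W_*(\xi)=|\xi|^3+3\sqrt3\,(\det\xi)^{-1}-6\sqrt3,\qquad\xi\in\Mp,
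\end{equation}
which is polyconvex and vanishes exactly on $SO(3)$. The theorem changes such a material only at arbitrarily large strains.

The proof has three ingredients. The first is that $SO(3)$ is incompatible with any bounded set of matrices which uniformly shorten the vectors of one fixed plane (Proposition \ref{h}). This is a transition layer estimate in the sense of Ball and James \cite{BJ}; see \cite{Ma,CM} for the case of two wells. The second is a nearly conformal staircase laminate, in the sense of \cite{Fa,CFM}, each of whose atoms stretches that plane more than all the preceding ones. Together they give a frame-indifferent quasiconvex function which vanishes at every atom and is positive at the barycentre. The third is that all atoms map $e_3$ to a multiple of itself. As in the classical laminate problems \cite{BJ87}, this prevents the microstructure from meeting the boundary condition exactly. Part b) uses the link between nearly conformal maps and degenerate elliptic equations, as in \cite{R,I}.

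Let us state the limits of the result. Our $W$ is anisotropic, and the construction does not cover two dimensions. Also, $W$ is not $W^{1,p}$-quasiconvex, as must be the case if an affine datum is to have no minimiser. Finally, the coercivity of order $p$ in b) holds for the integral, while the pointwise bound is cubic. We obtain arbitrary pointwise lower bounds only in the presence of a body force (Proposition \ref{force}).

Section 2 collects the notation and the known results we need. Section 3 contains the proof of Theorem \ref{main}. Section 4 treats body forces and the functional \eqref{Fd}.

\section{Preliminaries}

Our notation is as follows:
\begin{itemize}
\item $|\xi|$ is the Euclidean norm of a matrix, $\xi:\zeta$ the associated inner product, $\mathrm{Id}$ the identity, and $(a|b|c)$ the matrix with columns $a,b,c$;
\item $\Pi:=e_3^\perp$, and the vectors of $\Pi$ are called horizontal;
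\item $B_t\subset\R^3$ is the ball of radius $t$ centred at $0$, and $|E|$ is the Lebesgue measure of $E$;
\item functions in $W^{1,r}_0$ are extended by zero, and $c,C$ are positive constants which may vary;
\item $\psi:\R\to\R$ is a fixed smooth convex function with $\psi=0$ on $(-\infty,0]$, $\psi>0$ on $(0,+\infty)$ and $\psi(t)=t-1$ for $t\ge2$. Thus $0\le\psi'\le1$ and $\psi(t)\ge t-1$.
\end{itemize}

\begin{definition}
A continuous function $f:\M\to\R\cup\{+\infty\}$ is \emph{quasiconvex} if
$$|U|f(\xi)\le\int_Uf(\xi+\nabla\varphi)\,dx$$
for every $\xi$, every bounded open set $U$ and every $\varphi\in W^{1,\infty}_0(U;\R^3)$.
\end{definition}

Polyconvex functions are quasiconvex. Quasiconvexity is preserved by averages, by locally finite sums with non-negative coefficients, and by the substitution $\xi\mapsto\xi\zeta$ with $\zeta$ invertible. By Jensen's inequality it is also preserved by composition with a convex function which is non-decreasing in each argument. A finite quasiconvex $f$ is rank-one convex, so $z\mapsto f(\xi+e_3\otimes z)$ is convex on $\R^3$.

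The next two statements are Theorem 6.9 and Lemma 3.11 in \cite{D}.

\begin{theorem}\label{env}
If $g:\M\to\R$ is continuous and bounded below, then
$$Qg(\xi):=\inf\Big\{\int_{(0,1)^3}g(\xi+\nabla\varphi)\,dx:\ \varphi\in W^{1,\infty}_0((0,1)^3;\R^3)\Big\}$$
is continuous and quasiconvex.
\end{theorem}

The formula shows that $Qg$ is frame-indifferent whenever $g$ is.

\begin{lemma}\label{lam}
Let $\xi=(1-\theta)\xi_0+\theta\xi_1$, where $0<\theta<1$ and $\xi_1-\xi_0$ has rank one. Let $U$ be bounded and open, and let $\eps>0$. There are $\varphi\in W^{1,\infty}_0(U;\R^3)$ and disjoint open sets $U_0,U_1\subset U$ such that $\xi+\nabla\varphi=\xi_i$ in $U_i$ and
$$\big||U_1|-\theta|U|\big|\le\eps,\quad|U\setminus(U_0\cup U_1)|\le\eps,\quad\|\varphi\|_\infty\le\eps,\quad\dist(\xi+\nabla\varphi,[\xi_0,\xi_1])\le\eps\ \text{ a.e.}$$
\end{lemma}

We use Lipschitz truncation in the following form (see \cite[Section 6.6]{EG} and \cite[Appendix]{FJM}).

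\begin{lemma}\label{trunc}
For $\varphi\in W^{1,1}(\R^3;\R^3)$ and $s>0$ there is a Lipschitz map $\widetilde\varphi$ with
$$|\nabla\widetilde\varphi|\le Cs,\qquad|\{\widetilde\varphi\ne\varphi\}|\le\frac Cs\int_{\{|\nabla\varphi|>s\}}|\nabla\varphi|\,dx.$$
\end{lemma}

Part i) below is the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}; for $r\ne2$ see \cite[Section 2.4]{CS}. Part ii) combines the trace and Poincar\'e inequalities for fields of bounded deformation \cite[Chapter II]{T}.

\begin{theorem}\label{rig}
Let $1\le t\le2$ and let $u:\overline B_t\to\R^3$ be Lipschitz.
\begin{enumerate}
\item[i)] For $1<r<+\infty$ there is $R\in SO(3)$ with $\|\nabla u-R\|_{L^r(B_t)}\le C(r)\|\dist(\nabla u,SO(3))\|_{L^r(B_t)}$.
\item[ii)] There is an affine map $\pi$ with skew-symmetric gradient such that $\|u-\pi\|_{L^1(\partial B_t)}\le C\|\sym\nabla u\|_{L^1(B_t)}$.
\end{enumerate}
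\end{theorem}

Finally, we recall an estimate of DiBenedetto and Manfredi \cite{DM}.

\begin{theorem}\label{CZ}
Let $3\le p<+\infty$. Suppose that $v\in W^{1,p}(\R^3;\R^3)$ and $\Xi\in L^{p/2}(\R^3;\M)$ have compact support and $\dv(|\nabla v|\nabla v)=\dv\Xi$. Then $\|\nabla v\|_{L^p}^2\le C_p\|\Xi\|_{L^{p/2}}$, where $C_p$ depends only on $p$.
\end{theorem}

\section{Main Result}

In this section we prove Theorem \ref{main}. For $0<\delta<1$ and $L\ge2$ set
$$J_{\delta,L}:=\big\{\xi\in\M:\ |\xi|\le L,\ \ |\xi\tau|\le(1-\delta)|\tau|\ \text{ for all }\tau\in\Pi\big\}.$$
This compact set contains $0$, is invariant under left multiplication by rotations, and has distance at least $\delta$ from $SO(3)$.

\begin{proposition}\label{h}
There is a frame-indifferent quasiconvex function $h_{\delta,L}:\M\to\R$, smooth on $\Mp$, such that
$$h_{\delta,L}=0\ \text{ on }J_{\delta,L},\qquad h_{\delta,L}=-1\ \text{ on }SO(3),\qquad h_{\delta,L}(\xi)\le C(\delta,L)|\xi|.$$
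\end{proposition}

We first prove a local estimate. Write $J=J_{\delta,L}$ and, for a Lipschitz map $u$, put
$$d_u:=\dist(\nabla u,SO(3)\cup J),\qquad E_u:=\{x:\ \dist(\nabla u,J)\le\dist(\nabla u,SO(3))\}.$$

\begin{lemma}\label{local}
Given $\Lambda>0$, there are $\theta\in(0,1)$ and $C$, depending only on $\delta,L,\Lambda$, with the following property. If $|\nabla u|\le\Lambda$ in $B_2$ and $|E_u\cap B_1|\le\theta$, then
$$|E_u\cap B_1|\le C\int_{B_2}d_u\,dx.$$
\end{lemma}

\begin{proof}
Write $E=E_u$, $d=d_u$, and set
$$\eps:=\int_{B_2}d\,dx,\qquad\alpha(t):=|E\cap B_t|+\eps,\quad1\le t\le2.$$
We may assume $\eps\le\theta$, since otherwise there is nothing to prove. The function $\dist(\nabla u,SO(3))$ is bounded, and is at most $C\chi_E+d$. Hence
\begin{equation}\label{distr}
\int_{B_t}\dist(\nabla u,SO(3))^r\,dx\le C\alpha(t),\qquad1\le r\le2.
\end{equation}

\emph{Step 1.} We show that
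\begin{equation}\label{doubling}
\alpha(2)\le C\alpha(1).
\end{equation}
For a unit vector $\nu$ and a small $\gamma>0$ let
$$\Sigma(\nu):=(e_3\times\nu)\otimes(e_3\times\nu)+\gamma(\mathrm{Id}-\nu\otimes\nu).$$
This matrix is symmetric and positive semidefinite, and $\Sigma(\nu)\nu=0$. In particular $\Sigma(\nu):(\mathrm{Id}-\xi)\ge0$ for $\xi\in SO(3)$. Now let $\xi\in J$. The vector $e_3\times\nu$ is horizontal and $|\nu\otimes\nu-e_3\otimes e_3|=\sqrt2\,|e_3\times\nu|$, so
$$\Sigma(\nu):(\mathrm{Id}-\xi)\ge\delta|e_3\times\nu|^2+\gamma\big(2\delta-C|e_3\times\nu|\big)\ge2\gamma\delta-\frac{C^2\gamma^2}{4\delta}.$$
We fix $\gamma$ so that the right-hand side is at least $\gamma\delta$.

Fix $t\in(1,2)$. Let $R$ be given by Theorem \ref{rig} i) on $B_t$ with $r=2$, and set $v(x):=x-R^Tu(x)$. Both $J$ and $SO(3)$ are invariant under $R^T$, so the two inequalities above give
\begin{equation}\label{tang}
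\gamma\delta\,\chi_E\le\Sigma(\nu):\nabla v+Cd.
\end{equation}
For every rotation $S$ we have $\sym(\mathrm{Id}-S)=\frac12(\mathrm{Id}-S)^T(\mathrm{Id}-S)$. It follows that
$$|\sym\nabla v|\le C\big(|\nabla u-R|^2+\chi_E+d\big),$$
and thus $\|\sym\nabla v\|_{L^1(B_t)}\le C\alpha(t)$ by \eqref{distr}. Theorem \ref{rig} ii) provides $\pi$ with $\|v-\pi\|_{L^1(\partial B_t)}\le C\alpha(t)$.

We integrate \eqref{tang} over $\partial B_t$ with $\nu=x/t$. Since $\Sigma$ is symmetric, we may replace $v$ by $v-\pi$. Since $\Sigma\nu=0$, only tangential derivatives occur, and we may integrate by parts on the sphere. For a.e. $t$ we obtain
$$\alpha'(t)=\mathcal H^2(E\cap\partial B_t)\le C\int_{\partial B_t}\big(|v-\pi|+d\big)\,d\mathcal H^2\le C\alpha(t)+C\int_{\partial B_t}d\,d\mathcal H^2.$$
As $\eps\le\alpha(1)$, Gronwall's lemma yields \eqref{doubling}.

\emph{Step 2.} We show that, for $1\le s<t\le2$,
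\begin{equation}\label{super}
\alpha(s)\le\frac{C}{t-s}\,\alpha(t)^{4/3}+C_1\eps.
\end{equation}
Let $M(\xi):=\xi_{11}\xi_{22}-\xi_{12}\xi_{21}$. The upper left $2\times2$ block of $\xi$ has operator norm at most $1$ if $\xi\in SO(3)$, and at most $1-\delta$ if $\xi\in J$. Therefore $M(\mathrm{Id}-\xi)\ge0$ on $SO(3)$ and $M(\mathrm{Id}-\xi)\ge\delta^2$ on $J$.

This time let $R$ be given by Theorem \ref{rig} i) on $B_t$ with $r=3/2$, and let $v$ be $x-R^Tu$ minus its mean over $B_t$. Then
$$\delta^2\chi_E\le M(\nabla v)+Cd,$$
and, by the Sobolev--Poincar\'e inequality and \eqref{distr},
$$\|v\|_{L^3(B_t)}+\|\nabla v\|_{L^{3/2}(B_t)}\le C\alpha(t)^{2/3}.$$
Take $\phi\in C_c^\infty(B_t;[0,1])$ with $\phi=1$ on $B_s$ and $|\nabla\phi|\le2/(t-s)$. Integrating by parts,
$$\int\phi\,M(\nabla v)\,dx=-\int v_1(\partial_1\phi\,\partial_2v_2-\partial_2\phi\,\partial_1v_2)\,dx\le\frac{C}{t-s}\,\alpha(t)^{4/3}.$$
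This proves \eqref{super}.

\emph{Step 3.} Suppose that $\alpha(1)>2C_1\eps$. Since $\alpha$ is non-decreasing, the last term of \eqref{super} can then be absorbed, and $\alpha_k:=\alpha(1+2^{-k})$ satisfies $\alpha_{k+1}\le C2^k\alpha_k^{4/3}$. By \eqref{doubling}, $\alpha_0\le C\theta$. If $\theta$ is small enough, induction gives $\alpha_k\le8^{-k}\alpha_0$. Hence $\alpha(1)=0$, a contradiction. So $\alpha(1)\le2C_1\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{h}]
Let $\xi\in J$, $\varphi\in W_0^{1,\infty}((0,1)^3;\R^3)$ and $u:=\xi x+\varphi$. We claim that
\begin{equation}\label{layer}
|\R^3\setminus E_u|\le C_0\int_{\R^3}d_u\,dx,\qquad C_0=C_0(\delta,L).
\end{equation}
Apply Lemma \ref{trunc} with $s=4L$ and set $w:=\xi x+\widetilde\varphi$. Where $|\nabla\varphi|>4L$ we have $|\nabla\varphi|\le2d_u$. Consequently
$$|\nabla w|\le CL,\qquad|\{w\ne u\}|+\int_{\R^3}d_w\,dx\le C\int_{\R^3}d_u\,dx,$$
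and it suffices to prove \eqref{layer} for $w$.

The set $\R^3\setminus E_w$ has finite measure. If $x$ is one of its density points, the continuous function $r\mapsto r^{-3}|E_w\cap(x+B_r)|$ tends to $0$ as $r\to0$ and to $|B_1|$ as $r\to+\infty$. For some $r$ it thus equals the number $\theta$ of Lemma \ref{local}. That lemma, rescaled, gives
$$\theta\le Cr^{-3}\int_{x+B_{2r}}d_w\,dy.$$
So the Hardy--Littlewood maximal function of $d_w$ is at least $c(\delta,L)>0$ a.e. in $\R^3\setminus E_w$. The weak $(1,1)$ inequality proves \eqref{layer}.

Now consider the frame-indifferent function
$$g(\xi):=C_0\dist(\xi,SO(3)\cup J)-\Big(1-\frac2\delta\dist(\xi,SO(3))\Big)^+.$$
Evaluated at $\nabla u$, its second term is at most $1$ and vanishes on $E_u$. Hence \eqref{layer} says that $Qg\ge0$ on $J$. Moreover $-1\le Qg\le g\le C_0|\cdot|$. It follows that $Qg=0$ on $J$ and $Qg=-1$ on $SO(3)$.

To obtain a smooth function, carry out this construction with $J_{\delta/2,2L}$ in place of $J$, and set
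$$h(\xi):=\int_{\M}Qg(\xi\zeta)\,\phi(\zeta)\,d\zeta,$$
where $\phi$ is a smooth probability density supported near $\mathrm{Id}$. This function is quasiconvex and frame-indifferent. It is smooth on $\Mp$, as one sees by taking $\xi\zeta$ as the integration variable. If the support of $\phi$ is small enough, then $h=0$ on $J_{\delta,L}$ and $h(\mathrm{Id})<0$. A positive multiple of $h$ has all the required properties.
\end{proof}

We next construct the staircase. Its atoms are the matrices $P_k$ below, and its barycentre is $A_0$.

\begin{lemma}\label{stair}
Let $\eta>0$ be sufficiently small and $\lambda:=(1+\eta^2/2)^{1/2}$. There are matrices $A_k$, $k\ge0$, such that, for any numbers $0<t_k\le(\lambda-1)/3$, the matrices
$$P_k:=A_k-t_k(A_{k+1}-A_k)$$
satisfy:
\begin{enumerate}
\item[i)] $A_{k+1}-P_k$ has rank one, $A_k=(P_k+t_kA_{k+1})/(1+t_k)$, and $\det P_0<\det A_0$;
\item[ii)] $A_ke_3$ and $P_ke_3$ are positive multiples of $e_3$;
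\item[iii)] $\lambda^{-k}A_k$ and $\lambda^{-k}P_k$ lie within distance $C\eta$ of $SO(3)$, with $C$ an absolute constant;
\item[iv)] for all $\tau\in\Pi$, with $\rho_k:=\big(1+t_k^2(\lambda^2-1)^2\big)^{1/2}>1$,
$$|A_k\tau|\le\lambda^k|\tau|,\qquad\rho_k\lambda^{k-1}|\tau|\le|P_k\tau|\le\lambda^k|\tau|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\eta'\in(0,2\eta)$ by
\begin{equation}\label{etap}
\lambda^4(1-\eta'^2)=1-\eta^2,
\end{equation}
and let $s_k=0,\ \eta',\ \eta,\ -\eta$ for $k\equiv0,1,2,3\pmod4$, respectively. Denote by $k'$ the even element, and by $k''$ the odd element, of $\{k-1,k\}$. Starting from any unit vector $w_{-1}$ with $w_{-1}\cdot e_3=s_{-1}$, we choose unit vectors $w_k$, $k\ge0$, such that
$$w_k\cdot w_{k-1}=0,\qquad w_k\cdot e_3=s_k,\qquad\det(w_{k'}|w_{k''}|e_3)>0.$$
This is possible because the first two conditions have two solutions, for which the determinant equals $\pm(1-s_{k-1}^2-s_k^2)^{1/2}$. Set
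$$z_k:=\lambda^kw_k,\qquad A_k:=\big(z_{k'}\,\big|\,z_{k''}\,\big|\,\lambda^{4\lceil k/4\rceil}e_3\big).$$

In passing from $A_k$ to $A_{k+1}$, the column $z_k$ is kept and the column $z_{k-1}$ is replaced by $z_{k+1}$. If $k\not\equiv0\pmod4$ nothing else changes, so $A_{k+1}-A_k$ has rank one.

If $k\equiv0\pmod4$, the third column is also multiplied by $\lambda^4$. In this case $w_k$ is horizontal. The horizontal projections of $z_{k-1}$ and $z_{k+1}$ are therefore orthogonal to $w_k$. They point in the same direction, because $\det(w_k|w_{k\pm1}|e_3)>0$, and they have the same length by \eqref{etap}. Thus $z_{k+1}-z_{k-1}$ is parallel to $e_3$, and $A_{k+1}-A_k$ again has rank one. We also find $\det A_{k+1}=\lambda^4\det A_k$ for such $k$. Since the determinant is affine on rank-one lines, $\det P_0<\det A_0$. This proves i).

The columns of $\lambda^{-k}A_k$ are positively oriented, have lengths in $[\lambda^{-1},\lambda^3]$, and have mutual inner products of order $\eta$. As $t_k\le\eta^2$, properties ii) and iii) follow.

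For iv), note that $|w_{k+1}-w_{k-1}|\ge|s_{k+1}-s_{k-1}|\ge\eta$. Hence $w_{k-1}\cdot w_{k+1}\le1-\eta^2/2\le\lambda^{-2}$, that is,
$$z_{k-1}\cdot(z_{k+1}-z_{k-1})\le0.$$
Up to their order, the first two columns of $P_k$ are $z_k$ and $y_k:=z_{k-1}-t_k(z_{k+1}-z_{k-1})$. They are orthogonal, and
$$|y_k|^2\ge|z_{k-1}|^2+t_k^2|z_{k+1}-z_{k-1}|^2\ge\rho_k^2\lambda^{2k-2},\qquad|y_k|\le(1+3t_k)\lambda^{k-1}\le\lambda^k=|z_k|.$$
This gives the bounds for $P_k$. The bound for $A_k$ holds because $z_{k-1}\cdot z_k=0$.
\end{proof}

From now on $\eta$ is so small that, by iii),
\begin{equation}\label{sizes}
|A_k|,\,|P_k|\le2\lambda^k,\qquad|P_k^{-1}|\le2\lambda^{-k},\qquad\det A_k,\,\det P_k\ge\tfrac12\lambda^{3k}.
\end{equation}

\begin{lemma}\label{V}
There is a frame-indifferent quasiconvex function $V:\M\to[0,+\infty)$, smooth on $\Mp$, such that
$$V(A_0)>0,\qquad V(P_k)=0\ \text{ for all }k\ge0,\qquad V(\xi)=0\ \text{ for }|\xi|\le1.$$
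If $t_k$ does not depend on $k$, then $V(\xi)\le C(1+|\xi|^q)$ for some $q<+\infty$.
\end{lemma}

\begin{proof}
For $k\ge1$ choose $R_k\in SO(3)$ with $R_k\Pi=P_k\Pi$, let $\delta_k:=1-1/\rho_k$, and define
$$h_k(\xi):=h_{\delta_k,4}\big(\xi P_k^{-1}R_k\big).$$
Then $h_k$ is quasiconvex and frame-indifferent, and $h_k(P_k)=-1$. If $\tau\in\Pi$, the vector $P_k^{-1}R_k\tau$ belongs to $\Pi$, and by Lemma \ref{stair} iv) its length is at most $|\tau|/(\rho_k\lambda^{k-1})$. Together with \eqref{sizes}, this shows that
$$h_k(\xi)=0\qquad\text{if }|\xi|\le2\lambda^k\text{ and }|\xi\tau|\le\lambda^{k-1}|\tau|\text{ for all }\tau\in\Pi.$$
In particular, $h_k$ vanishes at $A_0$, at $P_0,\dots,P_{k-1}$, and on $\{|\xi|\le\lambda^{k-1}\}$.

Define recursively
$$\beta_k:=\det P_k+\sum_{j=1}^{k-1}\beta_j\,h_j^+(P_k),\qquad\text{and set}\qquad H(\xi):=\det\xi-\det P_0+\sum_{k\ge1}\beta_kh_k(\xi).$$
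The last sum is locally finite, so $H$ is quasiconvex, frame-indifferent and smooth on $\Mp$. We have $H(A_0)=\det A_0-\det P_0>0$ and $H(P_0)=0$, while $H(P_k)\le-\det P_0$ for $k\ge1$ by the choice of $\beta_k$. For $|\xi|\le1$ we have $H(\xi)\le3^{-3/2}-\frac12<0$. So we may take $V:=\psi\circ H$.

If $t_k$ is constant, so is $\delta_k$, and $h_k(\xi)\le C\lambda^{-k}|\xi|$ uniformly in $k$. The numbers $b_k:=\lambda^{-3k}\beta_k$ then satisfy $b_k\le C+C\sum_{j<k}b_j$, so $\beta_k$ grows at most geometrically. Only the indices with $\lambda^{k-1}<|\xi|$ contribute to $H(\xi)$, and the polynomial bound follows.
\end{proof}

The last lemma realises the staircase approximately by admissible deformations. We set $\mu_0:=1$ and $\mu_k:=t_0\cdots t_{k-1}$.

\begin{lemma}\label{maps}
Let $p>3$ and assume also that $t_k\le\lambda^{-p}/2$ for all $k$. Let $f:\Mp\to[0,+\infty)$ be continuous and $\eps>0$. Then there is a quasiconformal homeomorphism $u\in A_0x+W^{1,p}_0(\Omega;\R^3)$ with $\|u-A_0x\|_\infty\le\eps$ and
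$$\int_\Omega f(\nabla u)\,dx\le\eps+|\Omega|\sum_{k\ge0}\mu_kf(P_k).$$
\end{lemma}

\begin{proof}
By \eqref{sizes}, and since the determinant is affine on rank-one lines, each segment $[P_k,A_{k+1}]$ has a compact neighbourhood $N_k$ on which $|\xi|\le C\lambda^k$ and $\det\xi\ge\lambda^{3k}/4$.

Put $\Omega_0:=\Omega$. Given the open set $\Omega_k$, apply Lemma \ref{lam} in $\Omega_k$ to the splitting of $A_k$ in Lemma \ref{stair} i). Since $t_k/(1+t_k)<t_k$, we obtain $\varphi_k\in W_0^{1,\infty}(\Omega_k;\R^3)$ and disjoint open sets $U_k,\Omega_{k+1}\subset\Omega_k$ such that
\begin{gather*}
A_k+\nabla\varphi_k=P_k\ \text{ in }U_k,\qquad A_k+\nabla\varphi_k=A_{k+1}\ \text{ in }\Omega_{k+1},\qquad A_k+\nabla\varphi_k\in N_k\ \text{ a.e.},\\
|\Omega_{k+1}|\le t_k|\Omega_k|,\qquad\|\varphi_k\|_\infty+|\Omega_k\setminus(U_k\cup\Omega_{k+1})|\max_{N_k}f\le2^{-k-1}\eps.
\end{gather*}
Then $|U_k|\le|\Omega_k|\le\mu_k|\Omega|$ and $\|\nabla\varphi_k\|_{L^p}^p\le C\lambda^{pk}\mu_k\le C2^{-k}$. Hence $u:=A_0x+\sum_k\varphi_k$ belongs to $A_0x+W^{1,p}_0(\Omega;\R^3)$.

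The sets $\Omega_k\setminus\Omega_{k+1}$ cover almost all of $\Omega$, and $\nabla u=A_k+\nabla\varphi_k$ a.e. on each of them. This gives both estimates, as well as $|\nabla u|^3\le C\det\nabla u$. So $u$, extended by $A_0x$, has bounded distortion on $\R^3$, and is therefore open and discrete \cite{R}. It has degree one, so it is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: definition of $W$ and proof of a).} For $\omega>0$ let
$$\mathcal C_\omega:=\{\xi:\ |\xi|^3\le(3\sqrt3+\omega)\det\xi\},\qquad T(\xi):=|\xi|\xi-\sqrt3\cof\xi.$$
The inequality $3\sqrt3\det\xi\le|\xi|^3$ is an equality only for non-negative multiples of rotations, and $T$ vanishes on those. By compactness and homogeneity we can thus fix $\omega>0$ such that
\begin{equation}\label{Tsmall}
|T(\xi)|\le\frac{|\xi|^2}{2C_p}\qquad\text{for all }\xi\in\mathcal C_{2\omega},
\end{equation}
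with $C_p$ as in Theorem \ref{CZ}. By Lemma \ref{stair} iii) we can then fix $\eta$ so that all $A_k$ and $P_k$ belong to $\mathcal C_\omega$. We take $t_k:=\min\{(\lambda-1)/3,\lambda^{-p}/2\}$ for all $k$, and let $V$ be given by Lemma \ref{V}.

By the hypothesis on $W_*$ there is $a>0$ such that
$$W_*(\xi)\le\frac a2\det\xi\qquad\text{if }\xi\in\mathcal C_\omega\text{ and }\det\xi\ge1.$$
Let $b:=a\varrho^3+\varrho+1$, choose $\sigma\ge\max\{\varrho,2\}$ with $a\sigma^3/4\ge b+1$, and put $A:=\sigma A_0$. For a fixed integer $n\ge p$ define
\begin{align*}
D(\xi)&:=\psi\big(|\xi|^3-(3\sqrt3+\omega)\det\xi-\varrho^3\big)^n,\\
G(\xi)&:=a\det\xi+|\xi e_3|-b+D(\xi)+V(\xi/\sigma).
\end{align*}
The function $D$ is polyconvex and vanishes on $\mathcal C_\omega$. The function $G$ is quasiconvex, frame-indifferent and smooth on $\Mp$, and $|G(\xi)|\le C(1+|\xi|^q)$ for some $q$. Finally, set
$$W:=W_*+\psi(G-W_*+1)\ \text{ on }\Mp,\qquad W:=+\infty\ \text{ elsewhere}.$$
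The map $(s,t)\mapsto s+\psi(t-s+1)$ is convex and non-decreasing in each variable. It lies between $\max\{s,t\}$ and $\max\{s,t\}+1$, and it equals $\max\{s,t\}$ when $|s-t|\ge1$. Hence $W$ is a quasiconvex stored energy, smooth on $\Mp$ if $W_*$ is, and the upper bound in \eqref{growth} holds.

We have $D\ge0$ and $D(\xi)\ge|\xi|^3-(3\sqrt3+\omega)\det\xi-C$. So $G(\xi)\ge c|\xi|^3-C$ on $\Mp$, which gives the lower bound. If $\xi\in\Mp$ and $|\xi|\le\varrho$, then $D(\xi)=V(\xi/\sigma)=0$. Thus $G(\xi)\le-1$ and $W(\xi)=W_*(\xi)$. This proves a).

\emph{Step 2: proof of b).} Let $u\in\mathcal A_p$ with $I(u)<+\infty$, and extend it by $Ax$. Fix $\phi\in C_c^\infty(\R^3)$ equal to $1$ near $\overline\Omega$, and let $v:=\phi u$. Outside $\Omega$ the map $v$ does not depend on $u$. Since $\dv\cof\nabla v=0$, we have $\dv(|\nabla v|\nabla v)=\dv T(\nabla v)$.

If $\xi\notin\mathcal C_{2\omega}$, then $|\xi|^3-(3\sqrt3+\omega)\det\xi\ge c|\xi|^3$, and so $|T(\xi)|^{p/2}\le C(1+D(\xi))$. By Theorem \ref{CZ} and \eqref{Tsmall},
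$$\|\nabla v\|_{L^p}^2\le\frac12\|\nabla v\|_{L^p}^2+C\Big(1+\int_\Omega D(\nabla u)\,dx\Big)^{2/p}.$$
As $D\le W+b$ on $\Mp$, assertion b) follows.

\emph{Step 3: the value of the infimum.} Set
$$\ell(\xi):=a\det\xi+\xi_{33}-b,\qquad m:=\ell(A)|\Omega|.$$
Let $u\in\mathcal A_1$ have finite energy. By \eqref{growth}, $u-Ax$ is a compactly supported element of $W^{1,3}(\R^3;\R^3)$. Since $\ell$ is a null Lagrangian, $\int_\Omega\ell(\nabla u)\,dx=m$. From $W\ge G$ we deduce
\begin{equation}\label{lower}
I(u)\ge m+\int_\Omega\big(|\partial_3u|-\partial_3u_3\big)\,dx+\int_\Omega V(\nabla u/\sigma)\,dx\ge m.
\end{equation}

Now let $\xi$ be $A$ or one of the matrices $\sigma P_k$. Then $\xi\in\mathcal C_\omega$ and $\det\xi\ge\sigma^3/2$, so
$$G(\xi)-W_*(\xi)\ge\frac a2\det\xi-b\ge1$$
and $W(\xi)=G(\xi)$. By Lemma \ref{stair} ii) and Lemma \ref{V},
\begin{equation}\label{values}
W(\sigma P_k)=\ell(\sigma P_k),\qquad W(A)=\ell(A)+V(A_0).
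\end{equation}
Apply Lemma \ref{maps} with $f(\xi):=(W-\ell)(\sigma\xi)\ge0$ and $\eps=1/j$, and multiply the resulting maps by $\sigma$. We obtain quasiconformal homeomorphisms $u_j\in\mathcal A_p$ such that $u_j\to Ax$ uniformly and $I(u_j)\to m$. By b) they are bounded in $W^{1,p}$, so they converge weakly. In view of \eqref{lower}, the infimum of $I$ on $\mathcal A_r$ equals $m$ for every $1\le r\le p$.

\emph{Step 4: the infimum is not attained.} Suppose that $u=Ax+\varphi\in\mathcal A_1$ satisfies $I(u)=m$. Then both integrals in \eqref{lower} vanish. The first gives $\partial_3u_1=\partial_3u_2=0$ a.e. in $\Omega$. Since $Ae_3$ is parallel to $e_3$, the compactly supported functions $\varphi_1,\varphi_2$ satisfy $\partial_3\varphi_i=0$ in $\R^3$, and so they vanish identically.

Therefore $\nabla u=A+e_3\otimes\nabla\varphi_3$, where $\nabla\varphi_3$ has mean zero. The function $z\mapsto V(A_0+e_3\otimes z)$ is convex, so Jensen's inequality gives
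$$\int_\Omega V(\nabla u/\sigma)\,dx\ge V(A_0)|\Omega|>0.$$
This contradicts the vanishing of the second integral, and completes the proof of c).
\end{proof}

\begin{remarks}{\rm
{\bf 1)} By \eqref{values}, $\lim_jI(u_j)=m<I(Ax)$. So $I$ is not weakly lower semicontinuous on $\mathcal A_p$, even along homeomorphisms.

{\bf 2)} Since $G$ has $q$-growth, its quasiconvexity inequality extends to test maps in $W_0^{1,q}$. As $W\ge G$ with equality at $A$, the affine map minimises $I$ on $\mathcal A_q$. There is thus a Lavrentiev gap of size $V(A_0)|\Omega|$ between $\mathcal A_q$ and $\mathcal A_p$.}
\end{remarks}

\section{Body Forces and Damage}

The cubic bound on $W_*$ was used to make $W$ touch the null Lagrangian $\ell$ at all the matrices $\sigma P_k$. If the body rests on an elastic foundation, the infimum need not be identified, and $W_*$ may grow at any rate. The passage from the failure of $W^{1,p}$-quasiconvexity to non-existence, at the end of the next proof, is due to Ball and Murat \cite{BM}.

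\begin{proposition}\label{force}
Let $3<p<+\infty$ and $\varrho>0$, and let $W_*$ be any quasiconvex stored energy. There are $A\in\Mp$ and a quasiconvex stored energy $W\ge W_*$, equal to $W_*$ on $\{|\xi|\le\varrho\}$, with the following property. For every $\Omega$ with $|\partial\Omega|=0$, every $\gamma>0$ and every $1\le r\le p$, the functional
$$I_\gamma(u):=\int_\Omega W(\nabla u)+\gamma|u-Ax|^2\,dx$$
has no minimiser in $\mathcal A_r$. If $W_*$ grows at most polynomially on $\{\det\xi\ge1\}$, then $W-W_*$ can be taken of polynomial growth.
\end{proposition}

\begin{proof}
Fix $\eta$ as in \eqref{sizes}, and put $\sigma:=\max\{\varrho,2\}$ and $A:=\sigma A_0$. As $t_k$ varies, $P_k$ stays in a compact subset of $\Mp$. Hence $W_*(\sigma P_k)\le M_k$, with $M_k$ independent of the sequence $(t_j)$. Choose $t_k\le\min\{(\lambda-1)/3,\lambda^{-p}/2\}$ so small that $S:=\sum_k\mu_kM_k<+\infty$. In the polynomial case $M_k$ grows at most geometrically, and $t_k$ can be taken constant.

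With $V$ as in Lemma \ref{V}, define
$$W(\xi):=W_*(\xi)+\frac{S+2}{V(A_0)}\,V(\xi/\sigma).$$
By Lemma \ref{maps},
$$m_r:=\inf_{\mathcal A_r}I\le(S+1)|\Omega|<W(A)|\Omega|.$$

Let $u=Ax+\varphi\in\mathcal A_r$ have finite energy, and suppose first that $\varphi\in L^2$. By Vitali's theorem, almost all of $\Omega$ is covered by disjoint sets $x_i+r_i\Omega\subset\Omega$ with $r_i\le1/j$. Define $\varphi_j(x):=r_i\varphi((x-x_i)/r_i)$ on each of them. Then $Ax+\varphi_j\in\mathcal A_r$, $I(Ax+\varphi_j)=I(u)$ and $\|\varphi_j\|_{L^2}\le\|\varphi\|_{L^2}/j$. Hence $\inf_{\mathcal A_r}I_\gamma\le I(u)$.

Applied to the bounded map given by Lemma \ref{maps}, this shows that $\inf_{\mathcal A_r}I_\gamma\le(S+1)|\Omega|<I_\gamma(Ax)$. If $u$ were a minimiser of $I_\gamma$, then $u-Ax\in L^2$, and the same inequality would give $I_\gamma(u)\le I(u)$. This forces $u=Ax$, a contradiction.
\end{proof}

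We conclude by returning to \eqref{Fd}, where $W_0$ and $W_1\le W_0$ are the densities of the healthy and the damaged material. The perimeter term gives compactness of the phases, but it does not ensure existence when $W_0$ is merely quasiconvex.

\begin{proposition}
There are a polyconvex stored energy $W_1$, a quasiconvex stored energy $W_0$ with $W_0\ge W_1\ge|\cdot|^3-C$, and $A\in\Mp$, such that $F_d$ has no minimiser in $BV(\Omega;\{0,1\})\times\mathcal A_3$, for any $\Omega$ and any $\kappa>0$.
\end{proposition}

\begin{proof}
Take $W_*$ as in \eqref{model}. In the notation of the proof of Theorem \ref{main}, let
$$W_0:=W,\qquad W_1(\xi):=\max\{W_*(\xi),\ a\det\xi+|\xi e_3|-b\}.$$
Then $W_0\ge W_1\ge\ell$, so $F_d(\chi,u)\ge m+\kappa\int_\Omega\chi\,dx$ for every admissible pair. Since $F_d(0,u_j)=I(u_j)\to m$, the infimum of $F_d$ is $m$. A minimiser would have $\chi=0$ and $I(u)=m$, which Theorem \ref{main} excludes.
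\end{proof}

\end{document}
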